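\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,mathtools,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\kk}{\Bbbk}
\newcommand{\K}{\mathbb K}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cE}{\mathcal E}
\newcommand{\cB}{\mathcal B}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\pr}{pr}

\begin{document}

\title[Zero entropy and the Dixmier--Moeglin equivalence]{Periodic subvarieties of automorphisms of zero entropy and the Dixmier--Moeglin equivalence}
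\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\sigma$ be an automorphism of zero entropy of a projective variety in characteristic $0$. We prove that either $\sigma$ fixes a non-constant rational function, or its proper periodic subvarieties all lie in one proper closed subset. This gives the Zariski dense orbit conjecture for $\sigma$. It also proves, in every dimension, the conjecture of Bell, Rogalski and Sierra that noetherian twisted homogeneous coordinate rings satisfy the Dixmier--Moeglin equivalence. In dimension at least five, one step uses the recent non-vanishing and generalised abundance theorems.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Our result on primitive ideals}
Let $X$ be a projective scheme over a field $\kk$, with an automorphism $\sigma$ and an invertible sheaf $\cL$. Put $\cL_n=\cL\otimes\sigma^*\cL\otimes\dots\otimes\sigma^{(n-1)*}\cL$. The \emph{twisted homogeneous coordinate ring} is
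$$B(X,\cL,\sigma)=\bigoplus_{n\ge0}H^0(X,\cL_n),$$
with product $f\star g=f\cdot\sigma^{m*}g$ for $f$ of degree $m$. The sheaf $\cL$ is \emph{$\sigma$-ample} if $H^i(X,\cF\otimes\cL_n)=0$ for every coherent $\cF$, every $i>0$ and all large $n$. In that case the ring is noetherian \cite{AV,Kee}.

A prime ideal $P$ of a noetherian $\kk$-algebra $A$ is \emph{primitive} if it is the annihilator of a simple module. It is \emph{rational} if the Goldie quotient ring of $A/P$ has centre algebraic over $\kk$, and \emph{locally closed} if $\{P\}$ is locally closed in $\operatorname{Spec}A$. The algebra satisfies the \emph{Dixmier--Moeglin equivalence} if these three classes of primes coincide.

\begin{theorem}\label{thm:rings}
Let $\kk$ be an uncountable algebraically closed field of characteristic zero. Let $X$ be a projective scheme over $\kk$, let $\sigma$ be an automorphism of $X$, and let $\cL$ be $\sigma$-ample. Then $B(X,\cL,\sigma)$ satisfies the Dixmier--Moeglin equivalence.
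\end{theorem}

\subsection{The ring theoretic background}
Dixmier and Moeglin established the equivalence for enveloping algebras. Bell, Rogalski and Sierra proved Theorem~\ref{thm:rings} when $\dim X\le2$, using the classification of surface maps, and conjectured it in general \cite[Conjecture~8.5]{BRS}. Bell and Ghioca settled the case of abelian varieties \cite{BG23}.

The problem is a geometric one, because the homogeneous primes correspond to cycles of periodic subvarieties. By Keeler's theorem \cite{Kee}, a $\sigma$-ample sheaf exists exactly when $\sigma^*$ is quasi-unipotent on the space $N^1(X)$ of numerical divisor classes. We then say that $\sigma$ has \emph{zero entropy}.

\subsection{Our results on periodic subvarieties}
In their study of skew polynomial rings, Bell and Ghioca \cite{BG18} asked whether conditions (b) and (c) below are equivalent for a self-map of a variety. They proved that this is so on semiabelian varieties.

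\begin{theorem}\label{thm:periodic}
Let $X$ be an irreducible projective variety over an algebraically closed field $\kk$ of characteristic zero, and let $\sigma$ be an automorphism of zero entropy. The following are equivalent:
\begin{enumerate}[(a)]
\item every $\sigma$-invariant rational function on $X$ is constant;
\item a proper closed subset of $X$ contains every proper periodic subvariety;
\item a proper closed subset of $X$ contains an iterate of every proper periodic subvariety;
\item some point of $X(\kk)$ has a Zariski dense orbit.
\end{enumerate}
When they hold, the points with dense orbit form a non-empty open set.
\end{theorem}

The implication (a)$\Rightarrow$(b) is the case of automorphisms in \cite[Conjecture~1.3]{BG23}; see also \cite{BGT}. It fails in positive entropy, already for hyperbolic automorphisms of abelian surfaces. We deduce it from a structure theorem.

\begin{theorem}\label{thm:tower}
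In the setting of Theorem~\ref{thm:periodic}, assume that $\kk$ is uncountable. There are smooth projective varieties with automorphisms, an equivariant birational morphism $X_l\to X$, and equivariant surjective morphisms with connected fibres
$$X_l\to X_{l-1}\to\dots\to X_0=\operatorname{Spec}\kk$$
with the following property. There is $m\ge1$ such that, for every $i\ge1$ and every divisor $L$ on $X_i$, the divisor $\sigma^{m*}L-L$ is numerically trivial on the generic fibre of $X_i\to X_{i-1}$.
\end{theorem}

For surfaces this amounts to Gizatullin's theorem that a parabolic automorphism preserves a fibration of genus one.

\subsection{Connections with algebraic dynamics, and the method}
The implication (a)$\Rightarrow$(d) is the Zariski dense orbit conjecture \cite{AC,MS} for $\sigma$. Its content is over countable fields such as $\overline\Q$. Matsuzawa and Xie \cite{MX} proved it over $\overline\Q$ for birational maps of threefolds with first dynamical degree larger than $1$. Together with Theorem~\ref{thm:periodic}, this covers every automorphism of a projective threefold over $\overline\Q$. Numerical constraints on automorphisms of zero entropy are studied in \cite{DLOZ,HJ}. We do not treat birational maps, or the equivalence of (b) and (c) in positive entropy.

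Theorem~\ref{thm:tower} cannot be proved simply by finding one fibration and passing to its generic fibre. That fibre carries only a semilinear automorphism, and Sakai's surfaces \cite{Sak} show that a semilinear automorphism can be parabolic without preserving any fibration. We must show that such fibres do not occur inside a projective variety with a regular automorphism. To do so we attach to a hypothetical fibre a sequence of almost invariant adjoint divisors. We bound their Seshadri constants from below and their volumes from above. These bounds force the variety below the fibre to have bounded dynamics, and then a determinant vanishing on many graphs of iterates gives a contradiction.

Several ideas come from elsewhere. The differentiation and gap arguments go back to \cite{EKL,HK,AI}, and the zero estimate follows Philippon \cite{Phi}. We took the idea of comparing jets at a general point of a bundle over $Y\times Y$ with jets along the diagonal from our recollection of the proof of non-vanishing in \cite{OAIa}, where Frobenius is used. Our second determinant is a discrete analogue of the extactic divisor \cite{Per}. Lemma~\ref{lem:product} is suggested by the trichotomy for difference fields \cite{CH}. The passage from Theorem~\ref{thm:tower} to Theorem~\ref{thm:periodic} is modelled on the treatment of isotrivial systems in \cite{BLM,KM}.

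Results of the recent preprints \cite{OAIa,OAIb} are quoted only in Lemma~\ref{lem:uniruled}, where we state them. They are not needed when $\dim X\le4$.

\section{Reductions}\label{sec:reductions}

Until Theorem~\ref{thm:tower} is proved, ground fields are uncountable, algebraically closed and of characteristic zero. Results stated over $\mathbb C$ are used through the Lefschetz principle. We write line bundles additively, and $A\le B$ means that $B-A$ is pseudo-effective.

A \emph{system} is a smooth irreducible projective variety $Y$ over a field $\K$, together with an automorphism $\tau$ of the scheme $Y$ which covers an automorphism of $\K$ and is quasi-unipotent on $N^1(Y)$. It is \emph{autonomous} if $\tau$ is the identity on $\K$, and \emph{bounded} if $\tau^*$ has finite order on $N^1(Y)$. Any class is dominated by a multiple of any big class. So a system is bounded as soon as one big class is periodic. Likewise, by Kronecker's theorem, quasi-unipotence follows from polynomial growth of the iterates of one big class. It therefore passes to invariant subvarieties, images, generic fibres and birational models.

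A \emph{fibration} of $Y$ is a relatively algebraically closed subfield of $\K(Y)$ containing $\K$. We identify it with the foliation by its fibres. If it is invariant, then $\tau$ acts on the closure of the family of fibres in the Chow variety. By taking graphs and functorial resolutions, we can realise any chain of invariant fibrations by equivariant morphisms of systems. All morphisms of systems below are surjective with connected fibres. The geometric generic fibre becomes a system once we extend $\tau$ to its ground field, and we call it \emph{the fibre}. An invariant fibration of the fibre which is also Galois stable comes from an invariant fibration of $Y$.

A curve $\Gamma\subset Y$ is \emph{bounded} if the numbers $\tau^{j*}L\cdot\Gamma$ are bounded, for $L$ ample. We say that $Y$ is \emph{covered by bounded curves} if one passes through a very general point. This property is unchanged by iterating $\tau$, extending $\K$ or changing the model, and it passes from a fibre to the total space. Our main task is the following statement.

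\begin{theorem}\label{thm:curves}
An autonomous system of positive dimension is covered by bounded curves.
\end{theorem}

After iterating we may assume that $\partial=\tau^*-1$ is nilpotent on $N^1(Y)$. Periodic classes are then fixed. For an ample divisor $L$, let $e=e(Y)$ be the largest integer with $\partial^eL\not\equiv0$. This is the degree of the polynomial $j\mapsto\tau^{j*}L$, and it vanishes exactly when $Y$ is bounded. If $e>0$, we call $D=\partial^eL$ the \emph{top class}. It is fixed by $\tau$, and it has degree zero on bounded curves. Both $D$ and $(-1)^eD$ are limits of ample classes, so $D$ is nef and $e$ is even.

We call $Y$ \emph{tight} if it is unbounded and $D\cdot\Gamma>0$ for every curve $\Gamma$ through a very general point. The \emph{nef reduction} of $D$ \cite{BCE} is the fibration on whose general fibres $D$ is numerically trivial, and which contracts every $D$-trivial curve through a very general point. It is invariant and its base is not a point. Its fibres are points exactly when $Y$ is tight.

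\begin{lemma}\label{lem:tower}
If Theorem~\ref{thm:curves} holds in dimension at most $n$, then so does Theorem~\ref{thm:tower}.
\end{lemma}

\begin{proof}
Among the invariant fibrations of $X$ whose fibre is covered by bounded curves, take one whose fibre has least dimension. This fibre is bounded, since otherwise the nef reduction of its top class would have a smaller fibre covered by bounded curves. Now apply induction to the base.
\end{proof}

\begin{lemma}\label{lem:Delta}
Let $Y$ be unbounded. There are constants $\lambda\in\mathbb N$ and $C$ such that, for all integers $q\ge e$, the ample $\Q$-divisor $\Delta_q=\lambda q^{-e}\sum_{|j|\le q}\tau^{j*}L$ makes the following classes nef:
$$\Delta_q\pm\partial^{e-1}L,\qquad \Delta_q-qD,\qquad C(q^{-1}L+qD)-\Delta_q,\qquad C\Delta_q-\tau^{j*}\Delta_q\quad(|j|\le q).$$
If $Y$ is tight of dimension $n$, then $K_Y+2nD$ is pseudo-effective.
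\end{lemma}

\begin{proof}
For a curve $\Gamma$ put $a_i=\partial^iL\cdot\Gamma$. The polynomial $p(j)=\tau^{j*}L\cdot\Gamma=\sum_i\binom jia_i$ is positive on $\Z$. By equivalence of norms on polynomials of degree at most $e$, the sum $\sum_{|j|\le q}p(j)$ is comparable to $\sum_iq^{i+1}|a_i|$, with constants depending only on $e$. This gives the first, second and fourth assertions. We have $|a_i|\le Ca_0$ for all $i$, and $p(\pm q)>0$ gives $|a_{e-1}|\le C(qa_e+a_0/q)$. The third assertion follows.

If $K_Y+2nD$ is not pseudo-effective, it is negative on a covering family of curves $\Gamma$ \cite{BDPP}. By the Miyaoka--Mori theorem \cite[II.5]{Kol96}, a very general point then lies on a rational curve of $D$-degree at most $2n(D\cdot\Gamma)/(-K_Y\cdot\Gamma)<1$. So $Y$ is not tight.
\end{proof}

The next lemma compares a system with its fibre.

\begin{lemma}\label{lem:fibre}
Let $\rho\colon Y\to S$ be a morphism of systems with fibre $F$, and assume that $\tau$ is unipotent on the three spaces $N^1$.
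\begin{enumerate}[(a)]
\item If $S$ and $F$ are bounded, then $e(Y)\le2$. If equality holds, then over a general complete intersection curve in $S$ the top class of $Y$ is numerically a positive multiple of a fibre.
\item Suppose that $h^1(\cO_F)=0$ and $e(S)\le e(F)$. If $S$ is bounded or $\chi(\cO_F)\neq0$, then $e(Y)=e(F)$.
\item Suppose that $S$ is bounded, $F$ is tight and $e(Y)=e(F)$. Then $Y$ is tight or is covered by bounded curves.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $N_v\subset N^1(Y)$ be spanned by the divisors which do not dominate $S$. It is spanned by $\rho^*N^1(S)$ and the finitely many prime divisors lying over the critical values of $\rho$. The latter are permuted by $\tau$, so their classes are fixed. Let $N_0\supset N_v$ consist of the classes which vanish on $F$.

(a) We have $\partial N^1(Y)\subset N_0$ and $\partial N_v=0$. Up to tensoring with $\Q$, the quotient $N_0/N_v$ is the Mordell--Weil group of the Picard variety of the generic fibre, modulo its trace. The ample classes on $S$ and $F$ define a positive definite N\'eron--Tate form on it \cite{Con}. Since $\tau$ fixes those classes, it acts as a unipotent isometry, hence trivially. Thus $\partial^3=0$.

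If $e(Y)=2$, then $D$ is nef and vanishes on $F$. Over a general complete intersection curve, it is proportional to a fibre by the Hodge index theorem. If the factor were zero, the nef reduction of $D$ would map $Y$ to a point.

(b) Let $e=e(F)$. Here $N_0=N_v$, so $\partial^{e+1}L=\rho^*x+V$ with $V$ fixed. We claim that $x$ is fixed. This is clear if $S$ is bounded. Otherwise consider the equivariant map
$$r\colon N^1(Y)\to N^1(S),\qquad r(\zeta)=\rho_*\bigl(\zeta\cdot\operatorname{td}_{\dim F}(T_Y-\rho^*T_S)\bigr).$$
It satisfies $r(\rho^*x)=\chi(\cO_F)x$, and $\partial^{e+1}r(L)=0$ because $e(S)\le e$. Hence $\chi(\cO_F)x=-r(V)$ is fixed. So $\partial^{e+2}L\equiv0$, and $e(Y)=e$ by parity.

(c) The top class of $Y$ restricts to that of $F$. So the fibre $G$ of its nef reduction is generically finite over its image in $S$. An ample class on $S$ pulls back to a big fixed class on $G$, and $G$ is bounded. Either $G$ is a point or $Y$ is covered by bounded curves.
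\end{proof}

Call a system of positive dimension \emph{rigid} if $h^0(N)\le1$ for every line bundle $N$ whose numerical class is periodic. A rigid system is unbounded.

\begin{lemma}\label{lem:rigid}
Let $Y$ be a system of positive dimension.
\begin{enumerate}[(a)]
\item If $Y$ is not rigid, then the ratios of sections of line bundles with periodic class define an invariant fibration whose base is not a point. It is the Stein factorisation of the map given by one such line bundle.
\item The induced action on $N^1(\operatorname{Alb}Y)$ is quasi-unipotent. If $Y$ is rigid, then $h^1(\cO_Y)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), the field generated by these ratios is finitely generated, and we may tensor together the finitely many line bundles involved.

For (b), let $a$ be the Albanese map. Its image generates the Albanese variety, so $x\mapsto a^*x\cdot L^{\dim Y-1}$ is positive on non-zero nef classes. Hence ample classes on $\operatorname{Alb}Y$ grow polynomially under iteration. If $\operatorname{Alb}Y\neq0$, it therefore has a non-zero periodic nef rational class, namely an ample class or the top class. Such a class is pulled back from an ample class on a non-zero quotient abelian variety, so $Y$ is not rigid.
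\end{proof}

When $Y$ is a fibre, the fibration in (a) is Galois stable. Indeed, the Galois group acts on $N^1(Y)$ through a finite group, which commutes with a power of $\tau$.

\begin{lemma}\label{lem:product}
Let $Y_1,Y_2$ be systems over the same field with automorphism, neither of them covered by bounded curves. Then $Y_1\times Y_2$ has no invariant fibration whose fibres have positive dimension and are generically finite over their images in both $Y_1$ and $Y_2$.
\end{lemma}

\begin{proof}
Take a counterexample $\cF\subset T_1\oplus T_2$ with $\dim Y_1+\dim Y_2$ least, where $T_i$ is the tangent sheaf of $Y_i$. If $\cG\ne T_1$ is an invariant fibration of $Y_1$, then
\begin{equation}\label{eq:transversal}
\cF\cap(\cG\oplus T_2)=0.
\end{equation}
Otherwise we could replace $Y_1$ by the fibre of $\cG$ and obtain a smaller counterexample.

Suppose that $Y_1$ is not rigid, and take for $\cG$ the fibration in Lemma~\ref{lem:rigid}(a). By \eqref{eq:transversal}, a periodic class on $Y_1$ becomes big on the fibre of $\cF$. That fibre is then bounded, and $Y_1$ is covered by bounded curves. Hence $Y_1$ is rigid, and so is $Y_2$. In particular, every line bundle on the product has the form $N_1\boxtimes N_2$.

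Let $\cE$ be the saturated image of $\cF$ in $\pr_1^*T_1$. Write $a=\rk\cE$ and $\det\cE=N_1\boxtimes N_2$. The Pl\"ucker coordinates of $\cE$ form an element of
$$H^0(Y_1,\Lambda^aT_1\otimes N_1^{-1})\otimes H^0(Y_2,N_2^{-1}).$$
The class of $N_2$ is invariant, so the second factor has dimension one. Thus $\cE$ is pulled back from $Y_1$. It is an invariant fibration there, because the images of the fibres of $\cF$ are tangent to it and have dimension $a$. By \eqref{eq:transversal}, $\cE=T_1$. The same holds for $Y_2$. Therefore both factors have the same dimension $n$, and $\cF$ is the graph of an invariant generic isomorphism $\phi\colon T_1\to T_2$.

The polar divisor of $\phi$ is invariant. By rigidity it is $C_1\times Y_2+Y_1\times C_2$, with $C_1,C_2$ invariant. By the K\"unneth formula, $\phi=\sum\omega_i\otimes v_i$, where the $\omega_i\in H^0(\Omega_{Y_1}(C_1))$ are linearly independent and generically span $\Omega_{Y_1}$. Their $n$-fold wedge products lie in $H^0(K_{Y_1}+nC_1)$, which has dimension one. By Cramer's rule there are exactly $n$ of the $\omega_i$. Remove from $Y_1$ the divisor $C_1$ and the zeros of $\omega_1\wedge\dots\wedge\omega_n$. On the resulting open set $U$ the $\omega_i$ form a coframe, and $\cO(U)=\K$ by rigidity. Hence $d\omega_i=\sum_{j,k} c_{ijk}\,\omega_j\wedge\omega_k$, with constants $c_{ijk}=-c_{ikj}$.

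Let $(\omega_i')$ be the coframe dual to $(v_i)$. Then $\cF$ is defined by the forms $\vartheta_i=\omega_i-\omega_i'$. Since $\cF$ is integrable, the $\omega'_i$ have the same structure constants. So $d\vartheta_i\equiv2\sum c_{ijk}\,\omega_j\wedge\vartheta_k$ modulo products of two $\vartheta$'s. If $h$ is a rational first integral of $\cF$ and $dh=\sum h_i\vartheta_i$, then on a general fibre $W$ of $\cF$ we have
$$dh_k=-2\sum_{i,j}c_{ijk}\,h_i\,\omega_j .$$
Comparing orders of poles shows that the $h_k$ are regular on the normalisation of $U$ in $\K(W)$. They are thus integral over $\cO(U)=\K$, and so are constant on $W$. As there are $n$ independent first integrals, all $c_{ijk}$ vanish.

So $\omega_1$ is closed. We have $h^1(\cO_{Y_1})=0$. The components of $Y_1\setminus U$ are numerically independent, since a relation would give a non-constant unit on $U$. Hence $H^1_{\rm dR}(U)=0$, and $\omega_1=df$ with $f\in\cO(U)=\K$. This is absurd.
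\end{proof}

\section{Multiplicity estimates}\label{sec:mult}

Let $Y$ be smooth and projective of dimension $n$, let $M$ be a big $\Q$-divisor, and let $y$ be very general. The letter $k$ denotes a positive integer with $kM$ integral. For a finite set $\Sigma$, let $B_\Sigma(t)$ be the common zero locus of all the sections of all $kM$ which have multiplicity $>kt$ at each point of $\Sigma$. Put
$$b(t)=\dim_yB_y(t),\qquad s(M)=\min\{t:b(t)\ge1\},\qquad w(M)=\min\{t:b(t)=n\}.$$
These are the last and first successive minima of \cite{AI}. We use three facts from \cite{AI,ELMNP}.
\begin{itemize}
\item We have $s(M)^n\le\vol(M)\le w(M)^n$.
\item If $t<s(M)$, then $H^0(kM)$ generates $kt$-jets at $y$ for all large and divisible $k$.
\item If $M$ is nef, then $s(M)=\inf_\Gamma M\cdot\Gamma/\mult_y\Gamma$.
\end{itemize}
A non-zero section of a line bundle $N\le aM$ has multiplicity at most $aw(M)$ at $y$. Choosing bases adapted to the order of vanishing gives the following. If $N_1,N_2\le aM$ and $0\ne f\in H^0(N_1\boxtimes N_2)$, then
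\begin{equation}\label{eq:box}
\mult_{(y,y')}f\le2a\,w(M)
\end{equation}
whenever $y$ and $y'$ are each very general. The two points may coincide.

\begin{lemma}\label{lem:diff}
Let $\Sigma$ be $\{y\}$, or a segment of the orbit of $y$ under an automorphism of the variety $Y$. A section of $kM$ with multiplicity $>k(t+t')$ on $\Sigma$ has multiplicity $>kt'$ along every component $W$ of $B_\Sigma(t)$ that meets $\Sigma$.
\end{lemma}

\begin{proof}
This is the argument of \cite{EKL}. As $y$ is very general, the section and $W$ extend to families $f_u$ and $W_u$ over a smooth affine variety $U$ dominating the space of points $y$. A differential operator on $U$ of order at most $kt'$ turns $f_u$ into sections of multiplicity $>kt$ on $\Sigma_u$. These vanish on $W_u$. The total space $\mathcal W\subset U\times Y$ dominates $Y$, so at its general point the directions of $U$ span its normal space. Hence $f$ has multiplicity $>kt'$ along $\mathcal W$.
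\end{proof}

\begin{lemma}\label{lem:gap}
Let $\theta\ge8$. There are $t\in[s(M),\theta^{n-1}s(M)]$ and a fibration of $Y$ with fibres of positive dimension such that, for $t\le t'\le\theta t/2$, the set $B_y(t')$ coincides near $y$ with the fibre through $y$. This fibration is invariant under every birational self-map $g$, possibly semilinear, for which $\frac\theta2M-g^*M$ is $\Q$-linearly equivalent to an effective divisor on a resolution of $g$.
\end{lemma}

\begin{proof}
By the pigeonhole principle, $b(t)=b(\theta t)\ge1$ for some $t=\theta^is(M)$ with $0\le i<n$. Let $W$ be a component of $B_y(t)$ through $y$ of dimension $b(t)$. It is also a component of $B_y(\theta t)$. Let $y'$ be very general in $W$, and hence in $Y$. Lemma~\ref{lem:diff} gives
$$B_{y'}(t')\subset B_y(t+t')\subset B_y(\theta t),$$
and the last set equals $W$ near $y'$. By dimension, $B_{y'}(t')=W$ near $y'$.

So for very general $y$ there is a single component $W_y$ through $y$, it is independent of $t'$, and $W_{y'}=W_y$ for very general $y'\in W_y$. The map $y\mapsto[W_y]$ to the Chow variety is the required fibration. Finally, pull sections back by $g$ and multiply them by powers of a fixed section. This shows that $gW_y\subset B_{gy}(\theta t/2)$, so $gW_y=W_{gy}$.
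\end{proof}

\begin{lemma}\label{lem:zero}
Given $n$ and $m,\delta,C>0$, there is an integer $J$ with the following property. Let $\tau$ be an automorphism of the variety $Y$. Suppose that $s(M)\ge\delta$, that $\vol(M)\le C$, and that $\tau^{j*}M\le CM$ for $|j|\le J$. Then every section of $kM$ with multiplicity $>km$ at all $\tau^jy$, $|j|\le J$, has multiplicity $>km/2$ along the component through $y$ of the orbit closure of $y$.
\end{lemma}

\begin{proof}
Enlarge $C$ to an integer such that the classes $CM-\tau^{j*}M$ are big. Let $J=(n+1)J'$. For $0\le i\le n+1$ put
$$\Sigma_i=\{\tau^jy:|j|\le iJ'\},\qquad t_i=(2C)^{i-n-1}m/2,\qquad B_i=B_{\Sigma_i}(t_i).$$
By Lemma~\ref{lem:diff}, it suffices to show that $B_{n+1}$ contains the orbit of $y$.

Let $d_i$ be the largest dimension of a component of $B_i$ meeting $\Sigma_i$, and choose $i$ with $d_i=d_{i+1}=d$. We may assume $d<n$. Let $W$ be such a component of $B_i$. Pulling back sections as in the previous proof, we get $\tau^jW\subset B_{\Sigma_{i+1}}(Ct_i)$ for $|j|\le J'$. So these translates are components of $B_{i+1}$. By Lemma~\ref{lem:diff}, the sections defining $B_{i+1}$ have multiplicity $>kt_0$ along them.

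Take $k$ large and divisible, and let $P$ be the free part of $|kM|$ on a resolution. It generates $k\delta/2$-jets at the points of the orbit, so $P^d\cdot\tau^jW\ge(k\delta/2)^d$. If there are $\nu$ distinct translates, B\'ezout's inequality gives
$$\nu\,(kt_0)^{n-d}(k\delta/2)^d\le P^n\le Ck^n.$$
This bounds $\nu$ independently of $J'$. For $J'$ large, $W$ is therefore periodic and its whole cycle lies in $B_{i+1}$. That cycle contains the orbit of $y$.
\end{proof}

For the rest of this section, $M=K_Y+\Delta$ is big, and $\Delta$ is a nef and big $\Q$-divisor. By \cite{BCHM}, $M$ has a minimal model and an ample model.

We also use the following form of a theorem of Campana and P\u aun. If $Y'$ is smooth and projective, $\Delta'$ is nef, $K_{Y'}+\Delta'$ is pseudo-effective and $\gamma$ is a movable curve class, then
\begin{equation}\label{eq:CP}
\mu^{\max}_\gamma(\Omega_{Y'}^{\otimes j})\le j\,(K_{Y'}+\Delta')\cdot\gamma.
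\end{equation}
To see this, perturb $\Delta'$ to a small multiple of a smooth very ample divisor. On an adapted cover, the orbifold cotangent bundle contains the pullback of $\Omega_{Y'}$, and its determinant is the pullback of $K_{Y'}+\Delta'$. Its quotients have non-negative degree by \cite[Theorem~1.3]{CP}. This gives the case $j=1$, and maximal slopes add under tensor products \cite{GKP}.

\begin{lemma}\label{lem:cotangent}
\begin{enumerate}[(a)]
\item Let $a\in\mathbb N$. For large and divisible $k$ and all $0\le j\le k$,
$$h^0(\Sym^j\Omega_Y\otimes\cO(akM))\le C(n,a)\,\rk(\Sym^j\Omega_Y)\,k^n\vol(M).$$
\item Suppose that a non-zero section of $\Omega_Y^{\otimes j}\otimes N$ has multiplicity at least $\rho$ at each point of a finite set. Let $\mu$ be the blow-up of that set and $E$ its exceptional divisor. Then $\mu^*(N+jM)-(\rho-j(n-1))E$ is pseudo-effective.
\end{enumerate}
\end{lemma}

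\begin{proof}
(a) Let $P$ be the ample divisor on the ample model, so that $P^n=\vol(M)$. Let $\Gamma$ be a general complete intersection of members of $|lP|$, with $l$ large and fixed. A neighbourhood of $\Gamma$ is isomorphic to an open subset of $Y$, on which $P=M$. By \eqref{eq:CP} and the Mehta--Ramanathan--Flenner restriction theorem, $\mu^{\max}(\Omega_Y|_\Gamma)\le P\cdot\Gamma$.

Filter the sections by their order of vanishing along $\Gamma$. The $i$th graded piece embeds in the sum of $\binom{i+n-2}{i}$ copies of $H^0(\Gamma,\Sym^j\Omega_Y\otimes\cO((ak-il)P))$. This space is zero if $il>(a+1)k$. Its dimension is always at most $\rk(\Sym^j\Omega_Y)\bigl((a+1)k\,l^{n-1}P^n+1\bigr)$. Summing over $i$ gives the bound.

(b) On the blow-up $Y'$, the line bundle $\rho E-\mu^*N$ embeds in $\Omega_{Y'}^{\otimes j}$. Also $K_{Y'}+\mu^*\Delta=\mu^*M+(n-1)E$. Apply \eqref{eq:CP} and the duality of \cite{BDPP}.
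\end{proof}

\begin{lemma}\label{lem:subadj}
Suppose that the fibres in Lemma~\ref{lem:gap} have dimension less than $n$. Let $V\to Y$ be a resolution of a very general fibre. Then $s(K_V+\Delta|_V)\le2t+8n/\theta$.
\end{lemma}

\begin{proof}
Let $Y'$ be a $\Q$-factorial minimal model, with nef divisor $P=K_{Y'}+\Delta'$. Let $V'$ be the normalisation of the transform of the fibre. The sections of $kP$ with multiplicity $>k\theta t/2$ at $y$ cut out the fibre near $y$. By Lemma~\ref{lem:diff}, they have multiplicity $>k\theta t/4$ along it.

Taking the log canonical threshold of this linear system, we find an effective $\Theta\sim_\Q\lambda P$ with $\lambda\le4n/(\theta t)$ such that, at its generic point, the fibre is the only log canonical centre of $(Y',\Theta)$. Fix an ample $A$ and let $\eta>0$ be small. Tie breaking and Kawamata's subadjunction \cite{Kaw}, \cite[\S\S8.6--8.7]{Kol07} show that $(K_{Y'}+\lambda P+\eta A)|_{V'}-K_{V'}$ is $\Q$-linearly equivalent to an effective divisor. Since $\Delta$ is nef, the negativity lemma shows that the pullback of $\Delta'$ to a common resolution dominates that of $\Delta$. Thus the sections of multiples of $K_V+\Delta|_V$ inject into those of $((1+\lambda)P+\eta A)|_{V'}$, with the same multiplicities at general points.

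As $s(P)=s(M)\le t$, some curve $\Gamma\ni y$ has $P\cdot\Gamma<2t\mult_y\Gamma$. It lies in $B_y(2t)$, hence in the fibre. Letting $\eta\to0$, we get $s(K_V+\Delta|_V)\le2t(1+\lambda)$.
\end{proof}

\section{Tight systems}\label{sec:tight}

We begin with the lower bound. The uniformity of the constant is what allows induction on the dimension.

\begin{prop}\label{prop:lower}
Given $n,r,c\ge1$, there is $\delta>0$ with the following property. Let $(Y,\tau)$ be a system with $1\le\dim Y\le n$. Let $\Delta$ be a nef and big $\Q$-divisor, let $A_0,\dots,A_r$ be line bundles, and put $A_{r+1}=0$. Assume that:
\begin{enumerate}[(i)]
\item $\tau^*A_i\cong A_i+A_{i+1}$ for all $i$, and $A_i\equiv0$ for $i\ge2$;
\item $A_1$ has positive degree on every curve through a very general point;
\item the classes $\Delta\pm A_i$ and $c\Delta-\tau^*\Delta$ are nef, and $K_Y+\frac12\Delta$ is pseudo-effective.
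\end{enumerate}
Then $s(K_Y+\Delta)\ge\delta$.
\end{prop}

\begin{proof}
We may assume that $\dim Y=n$. Let $\delta'$ be the constant for $n-1$, with $\delta'=1$ if $n=1$. Put $M=K_Y+\Delta$. Then $K_Y\le M$, $\Delta\le2M$ and $\tau^*M\le2cM$. Fix an even integer $\theta\ge\max(8,4c+4,16n/\delta')$ and apply Lemma~\ref{lem:gap}. The resulting fibration is invariant.

If its fibre has dimension less than $n$, then the fibre inherits (i)--(iii). Lemma~\ref{lem:subadj} gives $\delta'\le2t+\delta'/2$, so $s(M)\ge\delta'/(4\theta^{n-1})$. We may therefore assume that
$$\epsilon:=w(M)\le\theta^{n-1}s(M).$$
It remains to bound $\epsilon$ from below. All constants below depend only on $n,r,c$. We put $m=\Lambda\epsilon$, with a large constant $\Lambda$ chosen in Step~2. We shall reach a contradiction when $\epsilon$ is small, and in particular $m\le1/2$.

For $a\in\Z^{r+1}$ put $A_a=\sum a_iA_i$. Let $Z\to Y\times Y$ be the torsor under $T=\mathbb G_m^{r+1}$ whose algebra is $\bigoplus_aA_a\boxtimes A_{-a}$. It has dimension $n'=2n+r+1$. Compactify it to a $(\mathbb P^1)^{r+1}$-bundle $\bar Z$ with boundary $Z_\infty$. Put $\eta=1/(4r+4)$ and $\bar M=M\boxtimes M+\eta Z_\infty$. Then
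$$H^0(k\bar M)=\bigoplus_{\max|a_i|\le k\eta}H^0(kM+A_a)\otimes H^0(kM-A_a),$$
and $\frac12kM\le kM\pm A_a\le\frac32kM$ in this range. By (i), $\tau\times\tau$ lifts to an automorphism of $Z$. This lift and the elements of $T$ satisfy the invariance condition of Lemma~\ref{lem:gap} for $\bar M$.

\smallskip
\emph{Step 1: $s(\bar M)>m$.} Suppose not. Lemma~\ref{lem:gap} gives a fibration of $Z$, invariant under $\tau$ and $T$, with fibres of positive dimension. Its fibre $W$ through a very general point $z$ is a component of $B_z(t)$, where $t\le\theta^{n'}m$.

Assume first that $W$ is not generically finite over its image in $Y\times Y$. Then its stabiliser in $T$ has positive dimension. The identity component does not depend on $z$, and it is normalised by $\tau$. Since $\tau$ acts on the characters of $T$ by a single Jordan block, this component contains the subgroup $T_0\cong\mathbb G_m$ which acts on weight $a$ through $a_0$.

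Consider the sections whose weights have the form $(a_0,0,\dots,0)$. They come from a variety of dimension $2n+1$, and for large divisible $k$ they form a space of dimension at least $c_1k^{2n+1}\vol(M)^2$. Since $\vol(M)\ge s(M)^n$, one of them is non-zero and has multiplicity $>k\rho$ at $z$, where $\rho=c_2\epsilon^{2n/(2n+1)}$. By Lemma~\ref{lem:diff}, it has multiplicity $>k(\rho-t)$ at every point of $T_0z$. The same is then true of each of its weight components. Now \eqref{eq:box} gives $\rho\le t+3\epsilon$, which is false for small $\epsilon$.

So $W$ is generically finite over its image. The images form an invariant fibration $\cF$ of $Y\times Y$. Take $W$ to be the geometric generic fibre, closed in $Z$, and let $W_0$ be the normalisation of the closure of its image. The line bundle $A_0\boxtimes(-A_0)$ has a tautological trivialisation on $Z$. Its norm from $W$ is a rational section of a multiple of that bundle on $W_0$. The zeros and poles lie in the locus over which $W$ is not finite, which is a proper invariant closed subset. Hence $\pr_1^*A_0-\pr_2^*A_0$ has periodic class on $W_0$. By (i), this means that $\pr_1^*A_1\equiv\pr_2^*A_1$ on $W_0$.

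By (ii), neither projection can contract a curve through a very general point of $W_0$. Also, (i) and (ii) show that $Y$ is not covered by bounded curves. So $\cF$ contradicts Lemma~\ref{lem:product}.

\smallskip
\emph{Step 2: a Wronskian.} Take $k$ large and divisible. Put $m$ in $\Q$ by adjusting $\Lambda$ slightly, and let $R=\binom{km+n'}{n'}$. By Step~1, there are weight vectors $f_1,\dots,f_R\in H^0(k\bar M)$ whose $km$-jets form a basis at a general point of $Z$. The determinant $\Phi$ of these jets is a non-zero weight vector. We may thus regard it as a section of $N_+\boxtimes N_-$ on $Y\times Y$, where
$$N_\pm=RkM+\frac{Rkm}{n'+1}K_Y\pm A_a,\qquad\max|a_i|\le Rk\eta.$$
Since $N_\pm\le2RkM$, \eqref{eq:box} gives $\mult_{(y,y)}\Phi\le4Rk\epsilon$.

Over the diagonal, $Z$ has a canonical section $Y_0\cong Y$. Its conormal bundle $\cE$ is an extension of $\cO^{r+1}$ by $\Omega_Y$. So $\Sym^j\cE$ is filtered by bundles $\Sym^i\Omega_Y$ with $i\le j$. By Lemma~\ref{lem:cotangent}(a), the sections with multiplicity $>2km$ along $Y_0$ have codimension at most
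$$\sum_{j\le2km}h^0(\Sym^j\cE\otimes\cO(2kM))\le C(km)^{n+r+1}k^n\epsilon^n\le C'\Lambda^{-n}R.$$
Choose $\Lambda>8$ so that this is at most $R/2$. After a change of basis in the span of the $f_i$, at least half of them have multiplicity $>2km$ along $Y_0$. Their $km$-jets vanish to order at least $km$ along $Y_0$. Hence $\mult_{(y,y)}\Phi\ge Rkm/2>4Rk\epsilon$, a contradiction.
\end{proof}

For a tight system we now put $M_q=K_Y+\Delta_q$, with $\Delta_q$ as in Lemma~\ref{lem:Delta}.

If $(X,\sigma)$ is autonomous, then Lemma~\ref{lem:rigid}(b) shows that $\sigma$ is quasi-unipotent on $\Pic^0(X)$. After iterating, $\partial$ is therefore nilpotent on $\Pic(X)$. We assume this from now on, and we take $L$ to be the restriction of an ample divisor on $X$.

\begin{cor}\label{cor:lower}
Let $Y$ be a tight system which is the fibre of a morphism from an autonomous system $X$; we allow $Y=X$. Let $F$ be $Y$, or a fibre of positive dimension of a morphism from $Y$. Then there is $\delta>0$ such that $s(M_q|_F)\ge\delta$ for all large $q$.
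\end{cor}

\begin{proof}
Apply Proposition~\ref{prop:lower} to the restrictions of $\Delta_q$ and of $A_i=\partial^{e-1+i}L$, where $e=e(Y)$. Lemma~\ref{lem:Delta} gives the hypotheses, with $r$ and $c$ independent of $q$.
\end{proof}

The upper bound comes from the fact that $\tau^{j*}L$ is a polynomial in $j$.

\begin{prop}\label{prop:upper}
Let $Y$ be a tight system.
\begin{enumerate}[(a)]
\item The volumes $\vol(M_q)$ are bounded as $q\to\infty$.
\item Let $Y\to\cB\to S$ be morphisms of systems. Suppose that $S$ and the fibre of $\cB\to S$ are bounded, and that $\cB$ is not. If $F$ is the fibre of $Y\to S$, then $\vol(M_q|_F)\to0$.
\end{enumerate}
\end{prop}

\begin{proof}
In case (a), let $S$ be a point and $F=Y$. Put $n=\dim F$, $b=\dim S$ and $t=2\dim Y+1$. Let $H$ be the pullback of a very ample divisor on $S$. Its class is fixed.

With $C$ as in Lemma~\ref{lem:Delta}, the divisor $K_Y+Cq^{-1}L+t(D+H)$ is big. Run a minimal model program for it \cite{BCHM}. Every step is negative for $K_Y+Cq^{-1}L$. By the bound $2\dim Y$ on lengths of extremal rays, every step is trivial for the nef Cartier divisors $D$ and $H$. So these divisors descend, and the program is over $S$. Let $P$ be the resulting nef divisor, pulled back to a common resolution. Since $M_q\le K_Y+Cq^{-1}L+CqD$, we have
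\begin{equation}\label{eq:vol}
\vol(M_q|_F)\le(P+CqD)^n\cdot H^b .
\end{equation}
For $|j|\le q^{1/e}$, the nef class $\tau^{-j*}P$, taken on a suitable model, satisfies
$$\tau^{-j*}P\le K_Y+Cq^{-1}\tau^{-j*}L+t(D+H)\le C_1L,$$
with $C_1$ independent of $q$.

In case (a), fix $0\le a\le n$. The polynomial
$$j\longmapsto P^{n-a}\cdot(\tau^{j*}L)^a=(\tau^{-j*}P)^{n-a}\cdot L^a$$
has degree at most $ea$, and it is bounded by a constant on the integers $|j|\le q^{1/e}$. Its coefficient of $j^{ea}$ is therefore $O(q^{-a})$. That is, $P^{n-a}\cdot D^a=O(q^{-a})$, and \eqref{eq:vol} is bounded.

In case (b), let $G$ be ample on $\cB$. By Lemma~\ref{lem:fibre}(a), $\tau^{j*}G$ is quadratic in $j$, and $\partial^2G\cdot H^{b-1}$ is a positive multiple of $H^b$. Apply the same argument to
$$j\longmapsto P^{n-a}\cdot(\tau^{j*}L)^a\cdot\tau^{j*}G\cdot H^{b-1},$$
which has degree at most $ea+2$. It gives $P^{n-a}\cdot D^a\cdot H^b=O(q^{-a-2/e})$. So \eqref{eq:vol} is $O(q^{-2/e})$.
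\end{proof}

In an autonomous system, the graphs of all the iterates lie in the same variety $X\times X$. This makes the two bounds incompatible.

\begin{prop}\label{prop:autonomous}
An autonomous system $(X,\sigma)$ with no non-constant invariant rational function is not tight.
\end{prop}

\begin{proof}
Suppose that $X$ is tight, of dimension $n$. By Lemma~\ref{lem:Delta}, Corollary~\ref{cor:lower} and Proposition~\ref{prop:upper}(a), there are constants $\delta$ and $C\in\mathbb N$ such that, for all large $q$, the divisor $M=M_q$ satisfies
$$s(M)\ge\delta,\qquad\vol(M)\le C,\qquad\sigma^{j*}M\le CM\quad(|j|\le q).$$
The divisor $M_2=M\boxtimes M$ has the same properties for $\tau=\sigma\times\sigma$, after enlarging $C$. We shall choose a small rational number $m>0$, then $J$ large, then $q\ge J$, and finally $k$ large and divisible. The constants $c_1,C_1$ below do not depend on these choices.

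The closures of very general orbits are the fibres of the map defined by the invariant rational functions \cite{AC}. So very general orbits in $X$ are dense. For very general $y\in X\times X$, the component $O_y$ through $y$ of its orbit closure thus dominates both factors. The $O_y$ form an invariant fibration, so Lemma~\ref{lem:product} gives $\dim O_y\ge n+1$.

Let $\mathcal J$ be the direct sum, over $|j|\le J$, of the pullbacks by $\tau^j$ of the bundle of $km$-jets of $kM_2$. Let $R$ be the generic rank of the evaluation map $H^0(kM_2)\otimes\cO\to\mathcal J$. By Lemma~\ref{lem:zero}, its kernel at $y$ consists of sections with multiplicity $>km/2$ along $O_y$. On the other hand, $kM_2$ generates $k\delta/2$-jets at $y$. Count the monomials of degree at most $km/2$ in the directions normal to $O_y$ and at most $k\delta/4$ in the tangent directions. This gives
$$R\ge c_1k^{2n}m^{n-1}.$$
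Choose $R$ sections whose images in $\mathcal J$ are generically independent. Their wedge product is a non-zero section $\Phi$ of $\Lambda^R\mathcal J$.

Let $X_l$ be the graph of $\sigma^l$, for $|l|\le J$, and put $m'=(2n+3)m$. By Lemma~\ref{lem:cotangent}(a), the sections with multiplicity $>km'$ along $X_l$ have codimension at most
$$\sum_{i\le km'}h^0\bigl(\Sym^i\Omega_X\otimes\cO(kM+k\sigma^{l*}M)\bigr)\le C_1k^{2n}m^n.$$
Fix $m$ so small that this is at most $R/2$. Since $X_l$ is invariant under $\tau$, the image in $\mathcal J$ of such a section vanishes to order at least $k(m'-m)$ along $X_l$. Hence $\Phi$ has multiplicity at least $(n+1)Rkm$ along \emph{every} $X_l$ with $|l|\le J$.

Restrict $\Phi$ to $\{x\}\times X$, with $x$ very general. There $\Lambda^R\mathcal J$ has a filtration by subbundles whose quotients are direct summands of bundles
$$\Omega_X^{\otimes i}\otimes\cO\Bigl(k\sum_{a=1}^R\sigma^{j_a*}M\Bigr),\qquad i\le Rkm,\quad|j_a|\le J.$$
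So one of these bundles has a non-zero section with multiplicity at least $(n+1)Rkm$ at all the points $\sigma^lx$, $|l|\le J$. By Lemma~\ref{lem:cotangent}(b), the class $(C+2)\mu^*M-2mE$ is big on the blow-up of these points. Thus a non-zero section of some $k'M$ has multiplicity $>k'm/(C+2)$ at all of them. For $J$ large, Lemma~\ref{lem:zero} says that this section vanishes on the orbit closure of $x$, which is $X$. This is a contradiction.
\end{proof}

\section{Proofs of Theorems \ref{thm:periodic} and \ref{thm:tower}}

We need one more fact about rigid systems, in order to apply Lemma~\ref{lem:fibre}(b).

\begin{lemma}\label{lem:uniruled}
A rigid system $F$ is uniruled.
\end{lemma}

\begin{proof}
We quote two theorems.
\begin{enumerate}[(1)]
\item \emph{Non-vanishing} \cite{OAIa}. A smooth projective variety with pseudo-effective canonical class has non-negative Kodaira dimension.
\item \emph{Generalised abundance} \cite{OAIb}. Let $(F',B')$ be a projective klt pair with $K_{F'}+B'$ pseudo-effective, and let $M'$ be a nef $\Q$-Cartier divisor. If $K_{F'}+B'+M'$ is nef, then it is numerically equivalent to a semiample divisor.
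\end{enumerate}
Suppose that $F$ is not uniruled. Then $K_F$ is pseudo-effective \cite{BDPP}. Let $D$ be the top class and $t=2\dim F+1$. By \cite{Has}, (1) implies the existence of minimal models. By \cite{HL,LT}, this in turn implies that the $(K_F+tD)$-minimal model program with scaling of an ample divisor terminates.

As in Proposition~\ref{prop:upper}, every step is $D$-trivial. On the resulting klt variety $F'$, the divisor $K_{F'}$ is pseudo-effective, $D$ descends to a nef class $D'\not\equiv0$, and $K_{F'}+tD'$ is nef. By (2), $K_{F'}+tD'$ is numerically equivalent to a non-zero semiample divisor. So a multiple of the fixed class $K_F+tD$ contains a line bundle with two independent sections. This contradicts rigidity.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:curves} and \ref{thm:tower}]
By Lemma~\ref{lem:tower}, it suffices to prove Theorem~\ref{thm:curves}. Let $(X,\sigma)$ be a counterexample of least dimension, over any ground field. No fibre of an invariant fibration of $X$ is covered by bounded curves.

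If $X$ had a non-constant invariant function, then an iterate of $\sigma$ would act on the geometric generic fibre of its Stein factorisation as an autonomous system of smaller dimension. That fibre would be covered by bounded curves, or else $X$ would be a curve, which is bounded. So $X$ has no such function.

Among the fibrations invariant under some iterate, choose one, $X\to B$, whose fibre $F$ has least positive dimension. We allow $B$ to be a point. The fibre $F$ is unbounded. By minimality, each Galois stable invariant fibration of $F$ has either a point as base or points as fibres. We apply this three times.
\begin{itemize}
\item The nef reduction of the top class shows that $F$ is tight.
\item Lemma~\ref{lem:rigid}(a) shows that $F$ is rigid, since no periodic class on $F$ is big. In particular $h^1(\cO_F)=0$.
\item The maximal rationally connected fibration, with Lemma~\ref{lem:uniruled}, shows that $F$ is rationally connected. In particular $\chi(\cO_F)=1$.
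\end{itemize}

Since $\dim B<\dim X$, Lemma~\ref{lem:tower} lets us assume that there are morphisms $B=B_l\to\dots\to B_0=\operatorname{Spec}\kk$ with bounded fibres. Let $Y_i$, $\cB_i$ and $S_i$ be the fibres of $X\to B_i$, of $B\to B_i$ and of $B_{i+1}\to B_i$. There are morphisms
$$Y_i\to\cB_i\to S_i.$$
The fibre of the first is $F$, the fibre of the second is $\cB_{i+1}$, and the fibre of the composite is $Y_{i+1}$. Replace $\sigma$ by an iterate which is unipotent on $\Pic(X)$ and on all the spaces $N^1$ involved.

We prove by descending induction on $i$ that $Y_i$ is tight, that $e(Y_i)=e(F)$, and that $\cB_i$ is bounded. This holds for $i=l$. Assume it for $i+1$. Lemma~\ref{lem:fibre}(a) gives $e(\cB_i)\le2\le e(F)$. Lemma~\ref{lem:fibre}(b), applied to $Y_i\to\cB_i$, then gives $e(Y_i)=e(F)$. Lemma~\ref{lem:fibre}(c), applied to $Y_i\to S_i$, shows that $Y_i$ is tight. If $\cB_i$ were unbounded, Proposition~\ref{prop:upper}(b) would give $\vol(M_q|_{Y_{i+1}})\to0$. But Corollary~\ref{cor:lower} bounds this volume below by a positive constant. So $\cB_i$ is bounded.

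For $i=0$ we find that $X$ is tight, which contradicts Proposition~\ref{prop:autonomous}.
\end{proof}

The equality $\chi(\cO_F)=1$ was needed only to exclude an unbounded $\cB_i$, and such a $\cB_i$ has dimension at least two. If $\dim X\le4$, Lemma~\ref{lem:uniruled} is therefore needed only for surfaces. There it follows from the classification of surfaces; see also \cite{LP}.

\begin{proof}[Proof of Theorem~\ref{thm:periodic}]
Clearly (b) implies (c), and (d) implies (a). If $h$ is a non-constant invariant function, then $\sigma$ permutes the components of each level set of $h$. A general level set has no component inside a given proper closed subset. So (c) implies (a).

If (b) holds, then the union of the proper periodic subvarieties is closed, since its closure is invariant and proper. A point has dense orbit exactly when it lies outside this union. This gives (d) and the last assertion.

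It remains to prove that (a) implies (b). Condition (a) is preserved by iteration and by extension of the algebraically closed field $\kk$. Condition (b) descends from such an extension, and from an equivariant birational model. So we may assume that $\kk$ is uncountable and that $X$ is the top of the tower in Theorem~\ref{thm:tower}. Let $\pi\colon X\to B$ be its top step, with $\dim B<\dim X$. After iterating, we may assume that $\sigma^*L\equiv L$ on the generic fibre, where $L$ is ample.

By induction on the dimension, $B$ has a dense invariant open subset $B^\circ$ with no proper non-empty invariant closed subset. Put $X^\circ=\pi^{-1}(B^\circ)$. The set of critical values of $\pi$ is invariant, so $\pi$ is smooth over $B^\circ$.

The isomorphisms $\sigma^j\colon X_b\to X_{\sigma^jb}$, for $j\in\Z$ and $b\in B^\circ$, all preserve the numerical class of $L$. Their graphs therefore have the same Hilbert polynomial. So they lie in a scheme of finite type over $B^\circ\times B^\circ$ which parametrises isomorphisms between fibres. Let $G$ be their Zariski closure in that scheme. The set
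$$\{(x,gx):g\in G,\ x\text{ in the source of }g\}\subset X^\circ\times X^\circ$$
is constructible. It is dense, because very general orbits are dense \cite{AC}. So it contains a non-empty open set $U$.

Let $Z\subsetneq X$ be closed and invariant. The set of points of $B^\circ$ over which $Z$ is not flat is closed, invariant and proper, and hence empty. Thus $b\mapsto Z_b$ is a morphism to the relative Hilbert scheme. The condition $g(Z_b)=Z_{b'}$ on an isomorphism $g\colon X_b\to X_{b'}$ is therefore closed. It holds for the $\sigma^j$, so it holds on $G$. If $Z$ contained a point $x\in\pr_1(U)$, it would contain the dense set $\{x':(x,x')\in U\}$. So every proper invariant closed subset lies in $X\setminus\pr_1(U)$, which proves (b).
\end{proof}

\section{Proof of Theorem \ref{thm:rings}}

A closed subset $Z\subset X$ is \emph{$\sigma$-irreducible} if $\sigma$ permutes its irreducible components in a single cycle. We use the criterion of Bell, Rogalski and Sierra \cite[Proposition~3.8]{BRS}. It states that, for $\kk$ uncountable and algebraically closed and $\cL$ $\sigma$-ample, the ring $B(X,\cL,\sigma)$ satisfies the Dixmier--Moeglin equivalence provided that every $\sigma$-irreducible $Z$ has either finitely many or uncountably many maximal proper $\sigma$-irreducible subsets.

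\begin{proof}[Proof of Theorem~\ref{thm:rings}]
Let $Z$ be $\sigma$-irreducible, with $m$ components, and let $Z_1$ be one of them. By Keeler's theorem \cite{Kee}, $\sigma$ has zero entropy. Hence so does the restriction of $\sigma^m$ to $Z_1$.

Suppose that $Z_1$ has no non-constant $\sigma^m$-invariant rational function. By Theorem~\ref{thm:periodic}, the union of the proper $\sigma$-irreducible subsets of $Z$ is a proper closed subset. The cycles of its components are the maximal ones, so there are finitely many.

Suppose instead that there is such a function. Its level sets show that the proper $\sigma$-irreducible subsets of $Z$ cover a dense open subset of $Z_1$. Each of them lies in a maximal one. As $\kk$ is uncountable, there must be uncountably many maximal ones. The criterion therefore applies.
\end{proof}

\end{document}
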